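\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{mainthm}{Theorem 1}
\newtheorem*{secondthm}{Theorem 2}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Transparent Connections and Higgs Fields in Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A connection and a Higgs field on a vector bundle form a transparent pair if their transport around every closed geodesic is the identity. Negatively curved surfaces carry nontrivial transparent pairs. We prove that closed negatively curved manifolds of dimension three and four carry none, provided in dimension four that the second Chern class of the bundle vanishes. There is no assumption on the pinching, on the rank or on the size of the pair, and the pair need not be unitary. The same conclusion holds in every higher dimension if the curvature operator can be made negative by adding a four-form. This covers the Gromov--Thurston manifolds. The proof restricts an invariant frame to great circles and obtains from it a closed two-form on the frame bundle, which degenerates to a hypersurface in the quadric of complex null directions.
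\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold and let $E\to M$ be a complex vector bundle of rank $r$. A \emph{pair} on $E$ consists of a connection $\nabla$ and a section $\Phi$ of $\End E$, called the Higgs field. All data are smooth. The pair is \emph{transparent} if, along every unit speed closed geodesic $\gamma$, all solutions of
\[ \nabla_{\dot\gamma}s+\Phi s=0 \]
close up with $\gamma$. It is \emph{trivial} if $\Phi=0$ and $E$ has a global parallel frame. The most basic uniqueness question for the non-abelian X-ray transform on a closed manifold is whether transparent pairs must be trivial.

On negatively curved surfaces the answer is no, and Paternain studied the unitary counterexamples in \cite{P1,P2}. In higher dimensions, Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} proved that a transparent unitary pair over a negatively curved manifold is trivial if its connection has no twisted conformal Killing tensors. This condition holds when the curvature of the connection is small, and Ceki\'c and Lefeuvre showed that it is generic \cite{CL1}. They also obtained uniqueness for unitary connections whose rank is small compared with the dimension \cite{CL2}. For pairs that are not unitary, Paternain and Salo \cite{PS1} proved that solutions of the transport equation are polynomial in the velocity. These results leave open whether nontrivial transparent pairs exist over negatively curved manifolds of dimension at least three.

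We answer this question under a condition on the metric that is automatic in dimensions three and four. Let $\cR$ be the curvature operator on $\Lambda^2TM$. A four-form $\varphi$ also defines a symmetric operator on bivectors, by $\langle\varphi\alpha,\beta\rangle=\varphi(\alpha\wedge\beta)$. We extend the metric complex bilinearly, and say that $M$ satisfies \emph{condition} (T) if at each point $x$ there is a real four-form $\varphi$ such that
\[ \langle(\cR+\varphi)(\zeta\wedge w),\bar\zeta\wedge\bar w\rangle<0 \tag{T} \]
for all nonzero $\zeta,w\in T_xM\otimes\C$ with $\langle\zeta,\zeta\rangle=\langle w,\zeta\rangle=\langle w,\bar\zeta\rangle=0$.

\begin{mainthm}
Let $M$ be a closed negatively curved manifold of dimension $n\geq3$ that satisfies condition \textup{(T)}. Let $E$ be a complex vector bundle over $M$, and if $n=4$ suppose that $c_2(E)=0$ in $H^4(M;\R)$. Then every transparent pair on $E$ is trivial.
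\end{mainthm}

By an observation of Thorpe, negative sectional curvature implies (T) when $n\leq4$. For matrix-valued pairs the question is therefore settled in these dimensions.

\begin{corone}
Let $M$ be a closed negatively curved manifold of dimension three or four. Let $A$ be a one-form and $\Phi$ a function on $M$, both with values in the complex $r\times r$ matrices. If $(d+A,\Phi)$ is transparent, then $\Phi=0$ and $A=-(du)u^{-1}$ for a smooth map $u:M\to GL(r,\C)$.
\end{corone}

\begin{cortwo}
Let $M$ be a closed manifold of dimension at least five. Suppose that $M$ has negative complex sectional curvature, or that at each point $\cR+\varphi$ is negative definite for some four-form $\varphi$. Then every transparent pair on every complex vector bundle over $M$ is trivial.
\end{cortwo}

Corollary 2 applies to the metrics of Gromov and Thurston \cite{GT}, whose pinching is arbitrarily poor, and to all metrics $C^2$-close to a complex or quaternionic hyperbolic one. We do not settle the question for arbitrary negatively curved metrics in dimension five and higher, nor for bundles with $c_2\neq0$ in dimension four. Section \ref{sec:conclusion} isolates what is missing.

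There is also a projective version of Theorem 1.

\begin{secondthm}
Let $M$ be as in Theorem 1, and if $n=4$ suppose that $c_2(\End E)=0$ in $H^4(M;\R)$. If the transport of $(\nabla,\Phi)$ around every closed geodesic is a scalar, then $\Phi$ is scalar and the holonomy of $\nabla$ around every loop is scalar.
\end{secondthm}

The proof starts from the dynamics of the geodesic flow. Transparency makes Brin's transitivity group \cite{Brin} trivial, so there is a flow-invariant frame $u$ over the unit tangent bundle. We must show that $u$ does not depend on the velocity. The known results needed for this reduction are collected in section \ref{sec:background}. In section \ref{sec:circles} we restrict $u$ to great circles and obtain a smooth map from the frame bundle to a Grassmannian. The transport equation gives a sign to the horizontal part of the pulled-back K\"ahler form, for a whole family of K\"ahler metrics. In section \ref{sec:divisor} we let these metrics degenerate, and the vertical part converges to an effective divisor. In section \ref{sec:proof} we show that negative curvature forces this divisor to be empty.

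The passage from loops to subspaces is the Grassmannian model of the loop group \cite{PrS}, which Segal applied to harmonic maps of surfaces \cite{Segal}. Paternain and Salo used loop groups to treat non-unitary pairs on simple surfaces \cite{PS2}. Our integral formula, Lemma \ref{lem:identity}, is a relative of the Pestov identity on the frame bundle \cite{CLMS}. The idea of modifying $\cR$ by a four-form is due to Thorpe \cite{Thorpe}.

\section{Notation and background}\label{sec:background}

Let $SM$ be the unit tangent bundle and $X$ the geodesic vector field. We write $E$ and $\nabla$ also for their pullbacks to $SM$. We use two results about the transport equation, both for a closed negatively curved manifold $M$.

\begin{thm}[Liv\v sic \cite{Livsic}, Kalinin \cite{Kalinin}, Ni\c tic\u a--T\"or\"ok \cite{NT}]\label{thm:livsic}
If $(\nabla,\Phi)$ is transparent, there is a smooth family of isomorphisms $u(x,v):\C^r\to E_x$, $(x,v)\in SM$, such that
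\begin{equation}\label{eq:transport}
\nabla_Xu+\Phi u=0.
\end{equation}
\end{thm}

Here Kalinin's theorem, applied to a symbolic model of the flow, shows that transport along geodesics is uniformly bounded. The classical argument of Liv\v sic then gives a H\"older invariant frame, and its smoothness is the regularity theorem of \cite{NT}.

\begin{thm}[Paternain--Salo \cite{PS1}]\label{thm:degree}
For any pair $(\nabla,\Phi)$, every smooth solution of $\nabla_Xs+\Phi s=0$ on $SM$ is a polynomial in $v$ whose coefficients are smooth tensors on $M$.
\end{thm}

In \cite{PS1} the bundle is trivial. The general case follows by adding to $E$ a complementary bundle with any connection. The theorem applies to the columns of $u$ and, through the dual pair, to the rows of $u^{-1}$. We fix $N\geq1$ such that $u$ and $u^{-1}$ have degree at most $N$ in $v$.

Our goal is to prove that each map $u_x=u(x,\cdot)$ is constant. For this purpose we may pass to the orientation cover, so we assume from now on that $M$ is oriented.

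\begin{lemma}\label{lem:null}
If $n=4$ and $c_2(E)=0$, then $u_x:S^3\to GL(r,\C)$ is null-homotopic.
\end{lemma}

\begin{proof}
This is clear if $r=1$. Otherwise let $k\in\pi_3(GL(r,\C))=\mathbb Z$ be the class of $u_x$. Choose a unit vector field with a single singularity, necessarily of index $\chi(M)$. Evaluating $u$ on this field trivializes $E$ outside a ball, with clutching class $k\chi(M)$. Hence $\int_Mc_2(E)=\pm k\chi(M)$. By a theorem of Milnor \cite{Chern}, a closed negatively curved four-manifold has $\chi(M)>0$. So $k=0$.
\end{proof}

Let $FM$ be the bundle of oriented orthonormal frames $e=(e_1,\dots,e_n)$, with fibers $F_x$ and with its natural volume. Let $X_i$ be the horizontal vector field that moves a frame by parallel transport in the direction $e_i$. Bivectors act on vectors by $(a\wedge b)c=\langle b,c\rangle a-\langle a,c\rangle b$. For a bivector $B$ at $x$, let $B^*$ be the vertical vector given by $\dot e_i=Be_i$, and put $Y_{ia}=(e_a\wedge e_i)^*$. The fields $X_i$ and $Y_{ia}$ preserve the volume. For $a\geq3$ the structure equations give
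\begin{equation}\label{eq:brackets}
[X_1,X_a]=\cR(e_a\wedge e_1)^*,\qquad [X_a,Y_{2a}]=X_2,\qquad [Y_{2a},X_1]=0.
\end{equation}
Our sign convention is that $\langle\cR(e_1\wedge e_2),e_1\wedge e_2\rangle$ is the sectional curvature.

At each point $x$ we use three complex manifolds built from $T_xM\otimes\C$:
\begin{align*}
\hat Q&=\{[v:t]:\langle v,v\rangle=t^2\},\\
Q&=\{[\zeta]:\langle\zeta,\zeta\rangle=0\},\\
\cY&=\{(\zeta,\eta):\langle\zeta,\zeta\rangle=\langle\eta,\eta\rangle=0,\ 2\langle\zeta,\eta\rangle=1\}.
\end{align*}
The quadric $Q$ is the hyperplane section $t=0$ of $\hat Q$, and it is irreducible because $n\geq3$. Its complement is the complexified unit sphere, to which $u_x$ and $u_x^{-1}$ extend as polynomial maps. The divisor of $\det u_x$ on $\hat Q$ is a multiple of $Q$ and has degree zero. Therefore $\det u_x$ is constant.

The map $\pi:\cY\to Q$, $(\zeta,\eta)\mapsto[\zeta]$, is a holomorphic fiber bundle with connected fiber $\C^*\times\C^{n-2}$. A frame $e\in F_x$ determines the point $(\zeta,\bar\zeta)\in\cY$, where
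\[ \zeta=\tfrac12(e_1+ie_2). \]
These points make up the manifold of orthonormal two-frames. It is a real form of $\cY$, so a holomorphic function that is not identically zero is nonzero at almost all of its points.

\section{Great circles and a closed two-form}\label{sec:circles}

For $y=(\zeta,\eta)\in\cY$ and $\lambda\in\C^*$, put
\[ v_y(\lambda)=\lambda^{-1}\zeta+\lambda\eta,\qquad U(\lambda)=u_x(v_y(\lambda)). \]
If $y$ comes from a frame, then $v_y(e^{i\theta})=\cos\theta\,e_1+\sin\theta\,e_2$ is a great circle. Both $U$ and $U^{-1}$ are Laurent polynomials with poles of order at most $N$. Thus the $\C[\lambda]$-module $U^{-1}E_x[\lambda]$ lies between $\lambda^N\C[\lambda]^r$ and $\lambda^{-N}\C[\lambda]^r$.

\begin{defn}
Let $W=\lambda^{-N}\C[\lambda]^r/\lambda^N\C[\lambda]^r$. We denote by $\Lambda=\Lambda(x,y)$ the image of $U^{-1}E_x[\lambda]$ in $W$.
\end{defn}

The space $\Lambda$ is isomorphic to the cokernel of the polynomial matrix $\lambda^NU$. Since $\det U$ is constant, $\Lambda$ has dimension $rN$. It is spanned by the columns of the matrices $\lambda^jU^{-1}$ with $0\leq j<2N$. Hence $\Lambda$ is a map into the Grassmannian $G$ of $rN$-planes in $W$, smooth in $(x,y)$ and holomorphic in $y$. In particular it defines a smooth map $\Lambda:FM\to G$.

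Let $\epsilon_0,\dots,\epsilon_{r-1}$ be the standard basis of $\C^r$. The vectors
\[ f_{rj+\alpha}=\lambda^j\epsilon_\alpha,\qquad -N\leq j<N,\quad 0\leq\alpha<r, \]
form a basis of $W$. For $0<\rho\leq1$, give $W$ the Hermitian metric in which they are orthogonal and $\|f_i\|=\rho^i$. In each of these metrics, multiplication by $\lambda$ has norm at most one. The Hilbert--Schmidt norm on $T_\Lambda G=\Hom(\Lambda,W/\Lambda)$ is a K\"ahler metric on $G$. Call its K\"ahler form $\omega_\rho$, and set
\[ \Theta_\rho=\Lambda^*\omega_\rho. \]
This is a smooth closed two-form on $FM$.

\begin{lemma}\label{lem:positive}
$\Theta_\rho(X_1,X_2)\geq0$ everywhere on $FM$.
\end{lemma}

\begin{proof}
Trivialize $E$ locally and write $\nabla=d+A$. Put $X_\pm=\frac12(X_1\pm iX_2)$. The flow of $\cos\theta\,X_1+\sin\theta\,X_2$ moves the vector $v_y(e^{i\theta})$ by the geodesic flow. So (\ref{eq:transport}), multiplied by $\lambda$, reads
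\[ X_+U+\lambda^2X_-U=-C(\lambda)U,\qquad C(\lambda)=A(\zeta)+\lambda\Phi+\lambda^2A(\bar\zeta). \]
This holds for $|\lambda|=1$, and hence as an identity of Laurent polynomials.

Let $\delta_i=d\Lambda(X_i)\in\Hom(\Lambda,W/\Lambda)$ and $\delta_\pm=\frac12(\delta_1\pm i\delta_2)$. The map $\delta_i$ is induced by $f\mapsto-U^{-1}(X_iU)f$. Since $C$ is a polynomial in $\lambda$, the matrix $U^{-1}CU$ preserves $U^{-1}E_x[\lambda]$. It follows that
\[ \delta_+=-\lambda^2\delta_-. \]
Multiplication by $\lambda$ preserves $\Lambda$ and has norm at most one on $W/\Lambda$. Therefore
\[ \Theta_\rho(X_1,X_2)=\omega_\rho(\delta_1,\delta_2)=\|\delta_-\|^2-\|\delta_+\|^2\geq0. \qedhere \]
\end{proof}

Curvature enters through the next formula. For a two-form $\Theta$ on $F_x$, possibly with distributional coefficients, define
\[ L_x(\Theta)=\int_{F_x}\sum_{a=3}^n\Theta\big(\cR(e_a\wedge e_1)^*,Y_{2a}\big). \]

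\begin{lemma}\label{lem:identity}
Every smooth closed two-form $\Theta$ on $FM$ satisfies
\[ (n-2)\int_{FM}\Theta(X_1,X_2)=\int_ML_x(\Theta)\,dx. \]
\end{lemma}

\begin{proof}
Integrate the equation $d\Theta(X_1,X_a,Y_{2a})=0$ over $FM$. The three derivative terms integrate to zero because the fields preserve volume. By (\ref{eq:brackets}), the three bracket terms give
\[ \int_{FM}\Theta\big(\cR(e_a\wedge e_1)^*,Y_{2a}\big)+\Theta(X_2,X_1)=0. \]
Now sum over $a\geq3$.
\end{proof}

The two lemmas together show that
\begin{equation}\label{eq:main}
\int_ML_x(\Theta_\rho)\,dx\geq0\qquad\text{for all }0<\rho\leq1.
\end{equation}
The integrand involves no derivatives of $u$ in the direction of $M$. We can therefore compute its limit as $\rho\to0$ one fiber at a time, without knowing how the limit depends on $x$.

\section{The limiting divisor}\label{sec:divisor}

Fix $x$ and identify $E_x$ with $\C^r$. The Pl\"ucker coordinates $F_I$ on $G$ are indexed by sets $I$ of $rN$ indices of the basis $(f_i)$. We write $|I|$ for the sum of the elements of $I$, and $f_I$ for the corresponding wedge product.

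By Gaussian elimination, each subspace of $W$ has a basis whose vectors have distinct lowest indices. These indices form its \emph{pivot set}. Among the nonzero Pl\"ucker coordinates of the subspace, the pivot set is the unique one with least $|I|$. Let $I_x$ be the pivot set of $\Lambda(x,y)$ for generic $y\in\cY$. Then $F_{I_x}$ is a nonzero holomorphic section of a line bundle over $\cY$, and every other coordinate that is not identically zero on $\cY$ has $|I|>|I_x|$.

The local ring of $\hat Q$ along $Q$ is a discrete valuation ring. If $\ell$ is a nonzero linear form, then $s=t/\ell(v)$ is a uniformizer. The Smith normal form gives
\begin{equation}\label{eq:smith}
u_x^{-1}=a\,\diag(s^{\mu_0},\dots,s^{\mu_{r-1}})\,b,
\end{equation}
where $a$ and $b$ are invertible over this ring and $|\mu_\alpha|\leq N$. We have $\sum\mu_\alpha=0$ because $\det u_x$ is constant. Put
\[ m_x=\tfrac12\sum_\alpha\mu_\alpha^2. \]
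If $m_x=0$, then $u_x$ has no pole on $\hat Q$ and so is constant.

\begin{lemma}\label{lem:divisor}
The divisor of $F_{I_x}$ on $\cY$ is $\pi^*\Delta_x$ for an effective, possibly zero, divisor $\Delta_x$ on $Q$. The exponents of $\lambda$ in the vectors $f_i$, $i\in I_x$, add up to $\frac12rN(N-1)-m_x$.
\end{lemma}

\begin{proof}
For $[\zeta]$ outside a proper algebraic subset of $Q$, the matrices $a$ and $b$ are regular and invertible at $[\zeta:0]$, and $\ell(\zeta)\neq0$. Let $y=(\zeta,\eta)$ be any point above such a $[\zeta]$. The curve $v_y(\lambda)$ is $[\zeta+\lambda^2\eta:\lambda]$ in $\hat Q$, and along it $s$ has a simple zero at $\lambda=0$. By (\ref{eq:smith}), $\Lambda(x,y)$ is the image in $W$ of
\[ a(v_y(\lambda))\,\diag(\lambda^{\mu_\alpha})\,\C[[\lambda]]^r. \]
The coefficients of $\lambda^j$ in the elements of order at least $j$ in this module form the subspace
\[ a([\zeta:0])\cdot\operatorname{span}\{\epsilon_\alpha:\mu_\alpha\leq j\}\subset\C^r. \]
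These subspaces determine the pivot set, which consequently depends only on $[\zeta]$. It equals $I_x$ for $[\zeta]$ in a nonempty Zariski open set.

Thus the zeros of $F_{I_x}$ lie over a proper algebraic subset of $Q$. Since $\pi$ is a fiber bundle with connected fibers, the divisor of $F_{I_x}$ is a pullback. Finally, the sum of the exponents is
\[ \sum_\alpha\sum_{j=\mu_\alpha}^{N-1}j=\tfrac12rN(N-1)-\tfrac12\sum_\alpha\mu_\alpha(\mu_\alpha-1)=\tfrac12rN(N-1)-m_x. \qedhere \]
\end{proof}

Next we find the cohomology class of $\Delta_x$. Let $H\in H^2(Q;\R)$ be the hyperplane class.

\begin{lemma}\label{lem:class}
Under the hypotheses of Theorem 1, the class of $\Delta_x$ is a multiple of $H$. If $u_x$ is not constant, then $\Delta_x\neq0$.
\end{lemma}

\begin{proof}
The unit circle acts on two-frames by $c\cdot(\zeta,\bar\zeta)=(c\zeta,\bar c\bar\zeta)$, with quotient $Q$. It acts on $W$ by the substitution $\lambda\mapsto\lambda/c$. Since $v_{c\cdot y}(\lambda)=v_y(\lambda/c)$, the spaces $\Lambda$ form an equivariant vector bundle over the two-frames. The coordinate $F_{I_x}$ is an equivariant map $\det\Lambda\to\C f_{I_x}$. It therefore descends to a section of a line bundle $\Hom(\det\Lambda,\C f_{I_x})$ on $Q$. By Lemma \ref{lem:divisor}, this section is locally a nonvanishing smooth multiple of an equation of $\Delta_x$. So the first Chern class of this line bundle is the class of $\Delta_x$.

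Let $V\subset T_xM$ be a subspace of dimension at least three on whose unit sphere $u_x$ is null-homotopic. We compute the Chern class on the subquadric $Q_V\subset Q$ determined by $V$. Let $\mathcal H$ be the Hardy space of $\C^r$-valued functions on the unit circle, and let $P$ be the orthogonal projection onto it. For a continuous map $w$ from the unit sphere of $V$ to $GL(r,\C)$, consider the Toeplitz operators
\[ \lambda^N\mathcal H\longrightarrow\mathcal H,\qquad f\longmapsto P\big((w\circ v_y)f\big). \]
They form a norm-continuous equivariant Fredholm family over the two-frames $y$ of $V$. Its index in equivariant $K$-theory depends only on the homotopy class of $w$; see \cite{Atiyah}.

For $w=u_x$ the operators are injective, and $U^{-1}$ identifies their cokernels with $\Lambda$. For $w=\mathrm{Id}$ they are injective with cokernel $\bigoplus_{0\leq j<N}\lambda^j\C^r$. Hence $\det\Lambda$ has the same equivariant Chern class as a constant line whose total exponent of $\lambda$ is $\frac12rN(N-1)$. The basic character of the circle descends to a line bundle of class $\pm H$. Comparing exponents with Lemma \ref{lem:divisor}, we find that the class of $\Delta_x$ restricts to $\pm m_xH$ on $Q_V$.

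Since $\pi_2(GL(r,\C))=0$, we may take for $V$ any three-dimensional subspace. Then $H\neq0$ on the conic $Q_V$, so $m_x>0$ implies $\Delta_x\neq0$. If $n=4$, Lemma \ref{lem:null} allows us to take $V=T_xM$, and the class of $\Delta_x$ is a multiple of $H$. If $n\neq4$, this is automatic because $H^2(Q;\R)=\R H$.
\end{proof}

We write $[\Delta_x]$ for the current of integration over $\Delta_x$, and also for its pullback under the submersion $F_x\to Q$.

\begin{prop}\label{prop:limit}
The numbers $L_x(\Theta_\rho)$ are bounded uniformly in $x$ and $\rho$. There is a universal constant $c>0$ such that, for every $x$,
\[ \lim_{\rho\to0}L_x(\Theta_\rho)=c\,L_x([\Delta_x]). \]
\end{prop}

\begin{proof}
Cover $FM$ by finitely many open sets, on each of which $E$ is trivialized and a fixed choice of $rN$ columns of the matrices $\lambda^jU^{-1}$ is a basis of $\Lambda$. On such a set, write the wedge product of this basis as $\sum F_If_I$. Each $F_I$ is a polynomial in $(e_1,e_2)$ of degree at most $rN^2$. The usual formula for the Fubini--Study form gives $\Theta_\rho=\frac12d\beta_\rho$, where
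\[ \beta_\rho=\sum_Iw_I\,d\arg F_I,\qquad w_I=\frac{\rho^{2|I|}|F_I|^2}{\sum_J\rho^{2|J|}|F_J|^2}. \]
Here $d\arg F_I$ means $\operatorname{Im}(dF_I/F_I)$ where $F_I\neq0$, and zero elsewhere.

Along an orbit of one of the fields $Y_{ia}$, the function $F_I$ is a trigonometric polynomial of bounded degree. Factor it into terms $e^{i\theta}-z$. Each of these contributes at most $2\pi$ to the integral of $|d\arg F_I|$ over the orbit. Hence the restriction of $d\arg F_I$ to $F_x$ is bounded in $L^1$, uniformly in $x$. Since $0\leq w_I\leq1$, the restrictions of the forms $\beta_\rho$ to $F_x$ are dominated by one integrable function, whose integral is bounded independently of $x$.

Use a partition of unity on $FM$ and integrate by parts along the fibers. This expresses $L_x(\Theta_\rho)$ as a finite sum of integrals of $\beta_\rho$ against smooth vertical vector fields that do not depend on $\rho$. The uniform bound follows.

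Now fix $x$. As $\rho\to0$, we have $w_{I_x}\to1$ wherever $F_{I_x}\neq0$, which is almost everywhere on $F_x$. By dominated convergence, $\beta_\rho\to d\arg F_{I_x}$ in $L^1$. By Lemma \ref{lem:divisor}, locally $F_{I_x}=g\cdot p([\zeta])$, where $g$ is smooth and nonvanishing and $p$ is a holomorphic equation of $\Delta_x$. The form $d\arg g$ is smooth and closed. The Poincar\'e--Lelong formula gives $d(d\arg p)=2\pi[\Delta_x]$, and this yields the limit.
\end{proof}

\section{Curvature and the proofs of the theorems}\label{sec:proof}

It remains to find the sign of $L_x([\Delta_x])$. A frame $e$ identifies the tangent space of $Q$ at $[\zeta]$ with the complex span of $e_3,\dots,e_n$, with coordinates $w_a$. Write a real $(1,1)$-current on $Q$ as $T=\frac i2\sum T_{a\bar b}\,dw_a\wedge d\bar w_b$. For a symmetric operator $\mathcal S$ on $\Lambda^2T_xM$, put
\[ \mathcal I_{\mathcal S}(T)=\int_Q\sum_{a,b\geq3}T_{a\bar b}\,\langle\mathcal S(\zeta\wedge e_a),\bar\zeta\wedge e_b\rangle. \]
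The measure on $Q$ is the image of the one on $F_x$, and the integrand does not depend on the choice of frame above $[\zeta]$.

\begin{lemma}\label{lem:L}
$L_x(T)=\frac12\mathcal I_{\cR}(T)$.
\end{lemma}

\begin{proof}
The vector $B^*$ projects to the tangent vector of $Q$ with coordinates $\langle B\zeta,e_b\rangle=\langle B,e_b\wedge\zeta\rangle$. In particular, $Y_{2a}$ projects to $\frac i2e_a$. Therefore
\[ \sum_aT\big(\cR(e_a\wedge e_1)^*,Y_{2a}\big)=\tfrac12\operatorname{Re}\sum_{a,b}T_{a\bar b}\,\langle\cR(e_a\wedge e_1),e_b\wedge\bar\zeta\rangle. \]
Substitute $e_1=\zeta+\bar\zeta$ and average over rotations of $(e_1,e_2)$. These rotations do not change $T_{a\bar b}$, so the term containing $\bar\zeta$ twice drops out.
\end{proof}

\begin{prop}\label{prop:sign}
Suppose that \textup{(T)} holds at $x$. If $\Delta$ is a nonzero effective divisor on $Q$ whose class is a multiple of $H$, then $L_x([\Delta])<0$.
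\end{prop}

\begin{proof}
We first show that $\mathcal I_\varphi([\Delta])=0$ for every four-form $\varphi$. The full orthogonal group $O(n)$ acts holomorphically on $Q$ and preserves a K\"ahler form $\omega_Q$ of class $H$. The pairing $(\varphi,T)\mapsto\mathcal I_\varphi(T)$ is $O(n)$-invariant. By the hypothesis on the class,
\[ [\Delta]=k\,\omega_Q+i\partial\bar\partial\psi \]
for a constant $k$ and an integrable function $\psi$.

Integration by parts gives $\mathcal I_\varphi(i\partial\bar\partial\psi)=\int_Q\psi\,\Psi_\varphi$, where the smooth function $\Psi_\varphi$ depends linearly and equivariantly on $\varphi$. The reflections $e_a\mapsto-e_a$ with $a\geq3$ fix $[\zeta]$. So they preserve the linear functional $\varphi\mapsto\Psi_\varphi([\zeta])$. Every basic four-form contains an index $a\geq3$ and changes sign under the corresponding reflection. Hence $\Psi_\varphi=0$. For the same reason the invariant functional $\varphi\mapsto\mathcal I_\varphi(\omega_Q)$ vanishes. This proves that $\mathcal I_\varphi([\Delta])=0$.

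Now take $\varphi$ as in (T). By Lemma \ref{lem:L},
\[ L_x([\Delta])=\tfrac12\,\mathcal I_{\cR+\varphi}([\Delta]). \]
The coefficients of $[\Delta]$ form a nonzero measure with values in the positive semidefinite Hermitian matrices. By (T), it is paired here with a negative definite Hermitian form. The result is strictly negative.
\end{proof}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem 1]
Let $u$ be given by Theorem \ref{thm:livsic}. By (\ref{eq:main}), Proposition \ref{prop:limit} and bounded convergence,
\[ \int_ML_x([\Delta_x])\,dx\geq0. \]
By Lemma \ref{lem:class} and Proposition \ref{prop:sign}, the integrand is nonpositive, and it is negative wherever $u_x$ is not constant. The set of such points is open, so it must be empty. Thus $u$ depends only on $x$. Equation (\ref{eq:transport}) becomes $\nabla_vu+\Phi u=0$ for all unit vectors $v$. Replacing $v$ by $-v$ gives $\Phi=0$ and $\nabla u=0$.
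\end{proof}

\begin{proof}[Proof of Corollaries 1 and 2]
In dimension three every bivector is decomposable, so negative sectional curvature makes $\cR$ negative definite. In dimension four, Thorpe's theorem \cite{Thorpe} (see also \cite{BM}) says that the sectional curvature is negative at a point if and only if $\cR+\varphi$ is negative definite there for some four-form $\varphi$. In both cases (T) holds, and Corollary 1 is Theorem 1 for the trivial bundle.

Each hypothesis of Corollary 2 implies (T). Each also implies negative sectional curvature, since $\langle\varphi\alpha,\alpha\rangle=0$ for real decomposable $\alpha$. So Theorem 1 applies.
\end{proof}

The examples mentioned after Corollary 2 satisfy its second hypothesis. The Gromov--Thurston metrics are locally hyperbolic or warped products whose curvature operator is diagonal in a basis of decomposable bivectors, so $\cR$ is negative definite. For complex and quaternionic projective spaces, a four-form making the curvature operator positive definite is given in \cite{BM}. Changing signs gives the hyperbolic case, and the condition is open.

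\begin{proof}[Proof of Theorem 2]
Give $\End E$ the induced connection and the Higgs field $[\Phi,\cdot\,]$. Its transport is conjugation by the transport of $(\nabla,\Phi)$, so this pair is transparent. By Theorem 1 it is trivial. Hence $\Phi$ and all holonomies of $\nabla$ commute with every endomorphism of the fiber.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Some restriction on the dimension and on the curvature is necessary. The complexified tangent bundle of an oriented surface of higher genus is transparent but not flat, and the same is true for a round sphere of any dimension $n\geq2$. Both facts are visible in Lemma \ref{lem:identity}: the formula is empty when $n=2$, and on the sphere its two sides have the same sign.

The remaining hypotheses, condition (T) and the vanishing of $c_2(E)$, served only to obtain the inequality of Proposition \ref{prop:sign}. In dimension four the quadric is $\C P^1\times\C P^1$. A divisor of unequal bidegree pairs nontrivially with the volume four-form, and so the argument does not apply to bundles with $c_2\neq0$.

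In dimension $n\geq5$, the general problem is reduced to a question about a single curvature tensor. Does negative sectional curvature imply $\mathcal I_{\cR}([\Delta])<0$ for every hypersurface $\Delta$ of the quadric $Q$? We have neither a proof nor a counterexample. A positive answer would remove condition (T) from Theorem 1.

\begin{thebibliography}{99}

\bibitem{Atiyah} M. F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford 19 (1968).

\bibitem{BM} R. G. Bettiol and R. A. E. Mendes, \emph{Strongly positive curvature}, Ann. Global Anal. Geom. 53 (2018).

\bibitem{Brin} M. Brin, \emph{The topology of group extensions of Anosov systems}, Math. Notes 18 (1975).

\bibitem{CL1} M. Ceki\'c and T. Lefeuvre, \emph{Generic dynamical properties of connections on vector bundles}, Int. Math. Res. Not. (2022).

\bibitem{CL2} M. Ceki\'c and T. Lefeuvre, \emph{Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

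\bibitem{CLMS} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, \emph{The Pestov identity on the frame bundle and associated homogeneous fibrations}, arXiv:2511.14556.

\bibitem{Chern} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955).

\bibitem{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem{GPSU} C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. 343 (2016).

\bibitem{Kalinin} B. Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011).

\bibitem{Livsic} A. N. Liv\v sic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972).

\bibitem{NT} V. Ni\c tic\u a and A. T\"or\"ok, \emph{Regularity of the transfer map for cohomologous cocycles}, Ergodic Theory Dynam. Systems 18 (1998).

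\bibitem{P1} G. P. Paternain, \emph{Transparent connections over negatively curved surfaces}, J. Mod. Dyn. 3 (2009).

\bibitem{P2} G. P. Paternain, \emph{Transparent pairs}, J. Geom. Anal. 22 (2012).

\bibitem{PS1} G. P. Paternain and M. Salo, \emph{Carleman estimates for geodesic X-ray transforms}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem{PS2} G. P. Paternain and M. Salo, \emph{The non-Abelian X-ray transform on surfaces}, arXiv:2006.02257.

\bibitem{PrS} A. Pressley and G. Segal, \emph{Loop Groups}, Oxford University Press, 1986.

\bibitem{Segal} G. Segal, \emph{Loop groups and harmonic maps}, in Advances in Homotopy Theory, London Math. Soc. Lecture Note Ser. 139, 1989.

\bibitem{Thorpe} J. A. Thorpe, \emph{On the curvature tensor of a positively curved 4-manifold}, Proc. Thirteenth Biennial Seminar of the Canadian Math. Congress, vol. 2, 1972.

\end{thebibliography}

\end{document}
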